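\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{quest}{Question}
\newtheorem{exam}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dimmc}{\dim_{\mathrm{mc}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Positive and two-positive Ricci curvature on products with spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

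\begin{abstract}
Let $B$ be a closed connected manifold. We prove that $B\times S^N$ admits a metric of positive Ricci curvature for large $N$ if and only if $\pi_1(B)$ is finite. We also prove that $B\times S^N$ admits a metric of two-positive Ricci curvature for large $N$, whatever $B$ is. If $B$ is a surface, every $N\geq2$ works. Thus two-positive Ricci curvature puts no dimension-independent bound on macroscopic dimension, and the conjecture that it forces a virtually free fundamental group fails in every dimension at least four. Along the way we show that every closed simply connected manifold of dimension at least five has positive Bakry--\'Emery Ricci curvature, which answers a question of Wei and Wylie in the negative.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\begin{definition}[$k$-positivity]
A symmetric $2$-tensor on a Riemannian manifold is \emph{$k$-positive} if at every point the sum of its $k$ smallest eigenvalues is positive.
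\end{definition}

On an $n$-manifold, $1$-positive Ricci curvature is positive Ricci curvature, and $n$-positive Ricci curvature is positive scalar curvature (PSC). Both conditions make the universal cover small in the following sense.

\begin{definition}[Macroscopic dimension \cite{Gro}]
A metric space $X$ has $\dimmc X\leq d$ if it maps continuously to a $d$-dimensional simplicial complex with fibers of uniformly bounded diameter.
\end{definition}

Let $M^n$ be closed. If $\Ric>0$, then $\dimmc\widetilde M=0$ by Myers' theorem. The fact that $B\times S^2$ is PSC for every closed $B$ led Gromov to conjecture that PSC implies $\dimmc\widetilde M\leq n-2$; a proof has now been given in \cite{OAI}. Kumar and Sen \cite{KS}, motivated by this conjecture, showed that even a circle fiber can make a bundle over an enlargeable manifold PSC.

Between the two extremes, the known constructions suggest that $k$-positive Ricci curvature should imply $\dimmc\widetilde M\leq k-1$. For instance, $B^{k-1}\times S^2$ has $k$-positive Ricci curvature. Wolfson \cite{Wol} proved that the condition survives surgeries of codimension at least $\max(n+2-k,3)$; see also \cite{CW}. Results in the direction of this bound hold under almost nonnegative Ricci curvature \cite{CM}. For $k=2$, Wolfson's theorem allows only connected sums, and the expected bound is the following conjecture.

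\begin{conjecture}[\cite{Wol,RW}]\label{conj}
A closed manifold with $2$-positive Ricci curvature has virtually free fundamental group.
\end{conjecture}

For $k=1$ the difficulty lies in constructing metrics. The surgery and gluing results for positive Ricci curvature, such as \cite{SY,Wra,Bur}, need strong geometric hypotheses. For both $k=1$ and $k=2$, one can ask for the analogue of the observation that $B\times S^2$ is PSC.

\begin{quest}\label{qn}
For which closed manifolds $B$ does $B\times S^N$ have $k$-positive Ricci curvature when $N$ is large?
\end{quest}

Lott \cite{Lott} related this question to the \emph{Bakry--\'Emery tensor}
$$\Ric_f=\Ric+\nabla^2f$$
of a metric $g$ and a function $f$. If $\Ric_f>0$ on $B$, then a warped product on $B\times S^N$ has positive Ricci curvature for large $N$. Wei and Wylie \cite{WW} asked whether a closed manifold with $\Ric_f>0$ must itself admit a metric with $\Ric>0$. The closest earlier work we know of is that of Reiser and Tripaldi \cite{RT}. They proved connected sum and surgery theorems for $\Ric_f>0$ under local geometric hypotheses, and deduced that closed simply connected spin $5$-manifolds have $\Ric_f>0$.

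\subsection{Main results}

All manifolds are smooth. The first two theorems answer Question \ref{qn} for every $k$, since $2$-positive tensors are $k$-positive for $k\geq2$.

\begin{theorema}\label{thmA}
For a closed connected manifold $B$, the following are equivalent.
\begin{enumerate}
\item $\pi_1(B)$ is finite.
\item $B\times S^N$ admits a metric of positive Ricci curvature for some $N\geq1$.
\item $B\times S^N$ admits such a metric for all sufficiently large $N$.
\end{enumerate}
\end{theorema}

\begin{theorema}\label{thmB}
Let $B$ be a closed manifold.
\begin{enumerate}
\item $B\times S^N$ admits a metric of $2$-positive Ricci curvature for all sufficiently large $N$.
\item If $B$ is a surface, this holds for every $N\geq2$.
\end{enumerate}
\end{theorema}

By Part (2), the manifolds $T^2\times S^{n-2}$ disprove Conjecture \ref{conj} in every dimension $n\geq4$. In dimension three the conjecture holds, by the classification of PSC manifolds. By Part (1), every finitely presented group is the fundamental group of a closed manifold with $2$-positive Ricci curvature. Taking $B=T^m$ shows that every macroscopic dimension $m$ occurs as well.

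Both theorems come from a statement about the Bakry--\'Emery tensor.

\begin{theorema}\label{thmC}
Let $W^m$ be a compact connected manifold, possibly with boundary. In each case below, $W$ admits a function $f$ and a metric with convex (or empty) boundary having the stated property.
\begin{enumerate}
\item If $m\geq5$ and $W$ is simply connected, then $\Ric_f>0$.
\item If $\pi_1(W)$ is finite and embeds in $SU(d)$, where $d\geq2$, and $m\geq2d^2-1$, then $\Ric_f>0$.
\item If $m\geq5$, then $\Ric_f$ is $2$-positive.
\end{enumerate}
\end{theorema}

Part (1) answers the question of Wei and Wylie in the negative; see Example \ref{eg-ww}.

The proofs have three main steps. First, handles of index at least three can be attached, using a cap modelled on the Bryant soliton. Second, such handles can also be removed, using a weighted analogue of the Gromov--Lawson neck \cite{GL}. The problem therefore depends only on the handles of index at most two, and for a finite group these can be taken from a homogeneous space. Third, for $k=2$, handles of index one and two can be attached. For warped products over a disc, index two is obstructed by the Gauss--Bonnet theorem. We avoid this by letting the conformal structure of the disc vary along the fibers, holomorphically with respect to a non-flat connection.

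\subsection{Organisation}
Section \ref{sec-adm} introduces admissible manifolds and the operations that preserve them. Section \ref{sec-proof} deduces the three theorems. Section \ref{sec-eg} gives examples.

\section{Admissible manifolds: definition and properties}\label{sec-adm}

Throughout, $k\in\{1,2\}$. A boundary is \emph{convex} if its second fundamental form is nonnegative, with the sign that makes a Euclidean ball convex. We write $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$, where $\Delta=\tr\nabla^2$.

\begin{definition}
A compact manifold $W$ is \emph{$k$-admissible} if it has a metric $g$ and a function $f$ such that $\Ric_f$ is $k$-positive and $\partial W$ is convex or empty.
\end{definition}

We use three elementary facts.

\begin{enumerate}
\item[(a)] Being $k$-positive is an open condition, preserved by adding a nonnegative tensor. Let $R$ and $Q\geq0$ be continuous symmetric tensors on a compact set. If $R$ is positive on $\ker Q$, then $R+KQ>0$ for large $K$.

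\item[(b)] A small conformal change, by a function with positive outward derivative, makes a convex boundary strictly convex. This also applies to two convex faces meeting at a right angle. That corner can then be rounded convexly, by taking a regularized maximum of strictly convex defining functions of the faces.

\item[(c)] Let $g=dx^2+\sum_i\rho_i(x)^2g_i$, where $g_i$ has dimension $d_i$ and $\Ric(g_i)=\kappa_ig_i$. If $f=f(x)$, the eigenvalues of $\Ric_f$ are
\begin{equation}\label{eq-warp}
f''-\sum_id_i\frac{\rho_i''}{\rho_i}
\qquad\text{and}\qquad
\frac{\kappa_i}{\rho_i^2}-\Delta_f\log\rho_i .
\end{equation}
\end{enumerate}

\subsection{Collars and bundles}

No boundary condition is imposed on $f$. This makes the metric near the boundary very flexible.

\begin{lemma}\label{lem-collar}
Let $W$ be $k$-admissible, with boundary $\Sigma$. Let $\hat g=ds^2+h_s$ be a metric on $\Sigma\times[1,b]$ with $\partial_sh_s>0$ at $s=1$. Suppose that $\Ric(\hat g)+K\nabla^2(s^2/2)$ is $k$-positive for all large $K$. Then, for some $K>0$, there is a pair $(g,f)$ on $W$ with $\Ric_f$ $k$-positive that equals $(\hat g,Ks^2/2)$ on a collar $\Sigma\times[1,b]$ of $\partial W=\Sigma\times\{b\}$.
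\end{lemma}

\begin{proof}
Make the boundary strictly convex, and extend the given pair slightly beyond it. We obtain $g=dt^2+g_t$ for $0\leq t\leq2\tau$, with $\partial_tg_t>0$ and $\Ric_f$ $k$-positive.

Choose $\Lambda$ with $\Lambda^2h_1>g_{2\tau}$. Since positive definite forms make up a convex cone, we can continue $g_t$ smoothly so that $\partial_tg_t>0$ on $[0,T]$, and $g_t=\Lambda^2h_s$ for $t\geq T$, where $s=1+(t-T)/\Lambda$. Extend $f$ so that it vanishes for $t\geq T$.

Choose a smooth function $\chi(t)$ that vanishes for $t\leq\tau$, has $\chi',\chi''>0$ for $t>\tau$, and equals $s^2/2$ plus a constant for $t\geq T$. Then
$$\nabla^2\chi=\chi''dt^2+\tfrac12\chi'\partial_tg_t$$
is nonnegative for $t\leq T$ and positive definite on $[2\tau,T]$. Hence $\Ric_{f+K\chi}$ is $k$-positive everywhere for large $K$. Finally, scale the metric by $\Lambda^{-2}$ and subtract a constant from the weight.
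\end{proof}

The lemma applies in particular to any cone metric $h_s=s^2h$, for which $\nabla^2(s^2/2)=\hat g$.

For closed $W$, the next lemma is Lott's construction \cite{Lott}.

\begin{lemma}\label{lem-sphere}
If $W$ is $k$-admissible, then $\partial(W\times D^{N+1})$ admits a metric of $k$-positive Ricci curvature for all large $N$.
\end{lemma}

\begin{proof}
The Ricci tensor of $g+\varrho^2g_{S^N}$ is block diagonal, with blocks
$$\Ric-N\frac{\nabla^2\varrho}{\varrho}
\qquad\text{and}\qquad
(N-1)\frac{1-|\nabla\varrho|^2}{\varrho^2}-\frac{\Delta\varrho}{\varrho}.$$
If $W$ is closed, take $\varrho=\eps e^{-f/N}$. The first block is $\Ric_f-df^2/N$, and the second tends to $+\infty$ as $\eps\to0$.

Otherwise, by Lemma \ref{lem-collar}, assume that $g=ds^2+s^2h$ and $f=f(s)$ near $\partial W=\{s=2\}$. Extend the collar to $s=3$ as $ds^2+w(s)^2h$. Require that $w'>0$ on $[2,3)$, and that $w=\mathrm{const}-(3-s)^2$ and $f=0$ near $s=3$.

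Choose a smooth function $\rho$ that is constant on $W$ and depends only on $s$ in the collar. Require that $\rho''<0$ on $(2,3)$, that $|\rho'|\leq|\rho''|$ near $s=2$, and that $\rho=\sin(3-s)$ near $s=3$. The tensor $Q=-\nabla^2\rho/\rho$ has eigenvalues $-\rho''/\rho$ and $-\rho'w'/(\rho w)$. It is nonnegative, and uniformly positive on $[2+\tau,3)$ for each $\tau>0$.

Set
$$\varrho=G(\rho)e^{-f/N},\qquad G(t)=t(1+t^2/\eps^2)^{-1/4}.$$
The function $G$ is odd with $G'(0)=1$. For $t>0$ it is concave and satisfies $\frac12\leq tG'/G\leq1$. The warped product therefore closes up smoothly at $s=3$, to a metric on $\partial(W\times D^{N+1})$. Its first block is
$$\Ric_f-\frac{df^2}N+N\frac{\rho G'}GQ-N\frac{G''}Gd\rho^2+2\frac{G'}G\rho'f'ds^2
\ \geq\ \Ric_f-\frac{df^2}N+\Big(\frac N2-C\Big)Q,$$
with $C$ independent of $N$ and $\eps$. For large $N$ this is $k$-positive, and uniformly positive near $s=3$.

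Near $s=3$ we have $|\nabla\varrho|\leq1$, so the second block is at least $\frac12\tr Q$. Elsewhere, as $\eps\to0$, we have $\varrho\to0$ with bounded logarithmic derivatives. There the second block tends to $+\infty$ while the first stays bounded.
\end{proof}

\begin{lemma}\label{lem-bundle}
A linear disc bundle of rank at least two over a $1$-admissible manifold is $1$-admissible.
\end{lemma}

\begin{proof}
Take a connection metric whose fibers are round hemispheres of radius $\eps$. In a geodesic collar of the base, let the connection be pulled back from the boundary. Pull back $f$.

By O'Neill's formulas \cite[9.70]{Bes}, the horizontal block of $\Ric_f$ converges to that of the base as $\eps\to0$. The mixed block tends to zero and the vertical block tends to $+\infty$. The face formed by the equators is totally geodesic, and the face over the boundary is convex. They meet at a right angle, so (b) applies.
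\end{proof}

\subsection{Two-positive curvature over surfaces}

Let $(Y,g_Y,\phi)$ be one of the following:
\begin{itemize}
\item the unit sphere $S^\ell\subset\RR^{\ell+1}$, with $\ell\geq2$ and $\phi=0$;
\item a round ball about $0$ in $\RR^\ell$, with $\ell\geq3$ and $\phi=K|y|^2/2$, where $K>0$.
\end{itemize}
In both cases $\Ric_\phi\geq\kappa g_Y$ for some $\kappa>0$.

\begin{prop}\label{prop-twist}
Let $(C,g_C)$ be a compact surface, and let $F$ be a function on it. Suppose that $\Sc+\Delta F>0$ outside a closed disc in the interior of $C$. Then, for all small $\eps>0$, there is a metric on $C\times Y$ such that:
\begin{enumerate}
\item it equals $g_C+\eps^2g_Y$ near $\partial C\times Y$;
\item $\Ric_{F+\phi}$ is $2$-positive;
\item $C\times\partial Y$ is convex.
\end{enumerate}
\end{prop}

The positive term produced below is the one behind Calabi's observation that Hessian metrics of constant determinant have nonnegative Ricci curvature \cite{Cal}.

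\begin{proof}
\emph{The metric.} On $Y$, set
$$E_1=y_3\partial_1-y_1\partial_3,\qquad E_2=y_3\partial_2-y_2\partial_3,\qquad
\Pi=\zeta(|y|)\begin{pmatrix}y_1&-y_2\\-y_2&-y_1\end{pmatrix}.$$
Here $\zeta=1$ on the sphere. On the ball, $\zeta$ is a nonzero radial cutoff vanishing near $\partial Y$. The $E_i$ are Killing fields that preserve $\phi$ and $\zeta$ and are tangent to $\partial Y$. We have
\begin{equation}\label{eq-CR}
\tr\Pi=0,\qquad \sum_iE_i\Pi_{ij}=0,\qquad [E_1,E_2]=y_2\partial_1-y_1\partial_2 .
\end{equation}

A bar will denote the average over $Y$ with respect to $e^{-\phi}d\mathrm{vol}_Y$. Put $c_0=2\,\overline{\zeta^2(y_1^2+y_2^2)}>0$. Choose an orthonormal frame $\vartheta_1,\vartheta_2$ on a slightly larger open disc in $C$. Choose smooth functions $a,b$ compactly supported in that disc, with $b=1$ near $\operatorname{supp}a$ and
\begin{equation}\label{eq-choice}
\Sc+\Delta F+c_0a^2>0\quad\text{on }C.
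\end{equation}
For $\delta>0$, define
$$X_i=\vartheta_i+\delta^{-1}bE_i,\qquad P=\exp(\delta a\Pi),\qquad e_i=e^{-\eps^2w}\sum_jP_{ji}X_j .$$
The function $w$ will be chosen below. It will depend on $\delta$ but not on $\eps$, and it will be supported over $\operatorname{supp}a$.

Give the fibers the metric $\eps^2g_Y$. Declare $e_1,e_2$ to be orthonormal and orthogonal to the fibers. Outside $\operatorname{supp}b$ this is the product metric. The fibers are totally geodesic, since the flows of the $X_i$ carry them isometrically to one another. The horizontal metric in the frame $X_i$ is $\gamma=e^{2\eps^2w}P^{-2}$.

Put $f=F+\phi$. We first fix $\delta$ small and then let $\eps\to0$. Constants in $O(\delta)$ are uniform, and $o(1)$ tends to zero with $\eps$ for fixed $\delta$. Let $\mathsf H,\mathsf M,\mathsf V$ be the horizontal, mixed and vertical blocks of $\Ric_f$ in an orthonormal frame.

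\smallskip
\emph{The leading order.} After scaling by $\eps^{-2}$, the metric near a fiber converges smoothly to the metric $P(y)^{-2}+g_Y$ on $\RR^2\times Y$. The weight converges to $\phi$, up to a constant. This limit is $O(\delta)$-close in $C^2$ to the product. Hence, for small $\delta$ and $\eps$,
\begin{equation}\label{eq-blocks}
|\mathsf H|\leq\frac{\kappa}{8\eps^2},\qquad \mathsf V\geq\frac{\kappa}{2\eps^2}.
\end{equation}

\smallskip
\emph{The mixed block.} Let $U$ be a fixed local vector field on $Y$, and let $S_UX$ be the horizontal part of $\nabla_XU$. By the Koszul formula,
$$\nabla_{X_j}U=S_UX_j+[X_j,U],\qquad S_U=\tfrac12\gamma^{-1}U\gamma+o(1)=O(\delta)+o(1),$$
where the $o(1)$ terms also have $o(1)$ derivatives.

Since the fibers are totally geodesic, the Codazzi equation shows that vertical directions contribute nothing to $\Ric(U,X_j)$. Writing $\nabla^H$ for the horizontal part of $\nabla$, the horizontal part of $R(X_i,X_j)U$ is
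$$\big(\nabla^H_{X_i}(S_UX_j)-S_{[X_i,U]}X_j\big)-\big(i\leftrightarrow j\big)-S_U[X_i,X_j]^H .$$
We have $X_i\gamma=-2aE_i\Pi+O(\delta)+o(1)$, so the coefficients of $\nabla^H$ in the frame $X_i$ are uniformly bounded. Up to $O(\delta)+o(1)$, the first bracket is therefore $\frac12U(X_i\gamma)X_j=-aU(E_i\Pi)X_j$. Taking the trace and using \eqref{eq-CR},
$$\Ric(U,X_j)=-aU\Big(\sum_iE_i\Pi_{ij}-E_j\tr\Pi\Big)+O(\delta)+o(1)=O(\delta)+o(1).$$
Also $\nabla^2f(U,X_j)=-(S_UX_j)F=O(\delta)+o(1)$, because $X_j\phi=0$. Thus
\begin{equation}\label{eq-mixed}
\eps|\mathsf M|\leq O(\delta)+o(1).
\end{equation}

\smallskip
\emph{The horizontal trace.} Let $\mathbf n$ and $V$ be the vertical parts of $\sum_i\nabla_{e_i}e_i$ and $[e_1,e_2]$. Put $D=\sum_i(\dv e_i)e_i$ and $\omega=\langle\nabla e_1,e_2\rangle$. Total geodesy of the fibers gives
$$\sum_i\nabla_{e_i}e_i=\mathbf n-D,\qquad \sum_i\tr(\nabla e_i\circ\nabla e_i)=|D|^2-2\omega(V).$$
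Insert these into the identity
$$\Ric(e,e)=\dv(\nabla_ee)-e(\dv e)-\tr(\nabla e\circ\nabla e).$$
Add the horizontal trace of $\nabla^2f$, and evaluate $\omega(V)$ by the Koszul formula. With $\Xi=\sum_i(e_iF-2\dv e_i)e_i$, the result is
\begin{equation}\label{eq-trace}
\tr\mathsf H=\dv\Xi+\langle[V,e_1],e_2\rangle-\langle[V,e_2],e_1\rangle+(\dv\mathbf n-\mathbf n\phi)-|V|^2 .
\end{equation}

Let $\Theta$ be the sum of the first three terms, computed with $w=0$. It does not depend on $\eps$. Since $\det P=1$, we have $\mathbf n=-2\nabla^{g_Y}w$. Also $|V|^2=o(1)$. So
$$\tr\mathsf H=\Theta-2\Delta^Y_\phi w+o(1).$$
On each fiber, let $w$ be the solution of $2\Delta^Y_\phi w=\Theta-\overline\Theta$ with $\overline w=0$ and Neumann boundary condition. Outside $\operatorname{supp}a$ we have $\Theta=\Sc+\Delta F$, so $w=0$ there. We now have $\tr\mathsf H=\overline\Theta+o(1)$.

To compute $\overline\Theta$, put $w=0$. The volume form is then a product. By \eqref{eq-CR},
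$$\dv e_i=\sum_j(X_jP_{ji}+P_{ji}\dv\vartheta_j)=\dv\vartheta_i+O(\delta),$$
with the same bound on all derivatives in fixed coordinates. Hence $\Xi=\sum_j\xi_jX_j$, where $\xi_j=\vartheta_jF-2\dv\vartheta_j+O(\delta)$. The terms $E_j\xi_j$ have average zero, so
$$\overline{\dv\Xi}=\dv_C\Big(\sum_j\overline{\xi_j}\,\vartheta_j\Big)=\Delta F+\Sc+O(\delta).$$

The two bracket terms in \eqref{eq-trace} together equal
$$(P^{-1}VP)_{21}-(P^{-1}VP)_{12}.$$
For $p=\delta a\Pi$ we have $P^{-1}VP=Vp-\frac12[p,Vp]+O(|p|^2|Vp|)$. Over $\operatorname{supp}a$ we have $V=\delta^{-2}[E_1,E_2]+O(\delta^{-1})$. Since $Vp$ is symmetric, the bracket terms give
$$2(p_{11}Vp_{12}-p_{12}Vp_{11})+O(\delta)=2a^2\zeta^2(y_1^2+y_2^2)+O(\delta).$$
We conclude that
\begin{equation}\label{eq-gain}
\tr\mathsf H=\Sc+\Delta F+c_0a^2+O(\delta)+o(1).
\end{equation}

\smallskip
\emph{Conclusion.} By \eqref{eq-blocks} and the Cauchy--Schwarz inequality,
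$$\Ric_f\ \geq\ \Big(\mathsf H-\frac{4\eps^2}\kappa|\mathsf M|^2\Big)\oplus\frac\kappa{4\eps^2}.$$
The two smallest eigenvalues on the right belong to the first block. By \eqref{eq-choice}, \eqref{eq-mixed} and \eqref{eq-gain}, their sum is positive for small $\delta$ and all sufficiently small $\eps$.

Finally, $P=I$ near $\partial Y$, the $E_i$ are tangent to $\partial Y$, and $w$ satisfies the Neumann condition. So the second fundamental form of $C\times\partial Y$ is that of $\partial Y$ in the fiber, extended by zero.
\end{proof}

\subsection{Attaching handles}

We need a cap that can absorb an arbitrarily large slope of the weight. The following paraboloid is an explicit substitute for the Bryant soliton.

\begin{lemma}\label{lem-cap}
Let $j\geq3$ and $K>0$. Give $S^{j-1}\times[4,5]$ the metric $g_{S^{j-1}}+dt^2$ and the weight $F=Kt^2/2$. These extend over a disc $D^j$ attached at $t=5$, with $\Ric_F>0$.
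\end{lemma}

\begin{proof}
Put $p=j-1\geq2$. Consider $dx^2+r(x)^2g_{S^p}$ with weight $F(x)$, where $x$ is the distance from the centre, and put $v=-F'$. By \eqref{eq-warp}, the eigenvalues of $\Ric_F$ are
$$\lambda_1=-p\frac{r''}r-v',\qquad \lambda_2=-\frac{r''}r+(p-1)\frac{1-r'^2}{r^2}-\frac{vr'}r .$$
We have $\lambda_2\geq(p-\frac32)/(1+r^2)>0$ whenever
\begin{equation}\label{eq-cap}
r''\leq0,\qquad 0\leq r'\leq(1+r^2)^{-1/2},\qquad v\leq\tfrac12r(1+r^2)^{-1/2}.
\end{equation}
Start with $r(0)=0$, $r'=(1+r^2)^{-1/2}$ and $F=-r^2/4$. This is smooth at the centre, satisfies \eqref{eq-cap}, and has $\lambda_1=(p-\frac12)(1+r^2)^{-2}>0$.

Fix a large $x_0$. For $x\geq x_0$, decrease $v'$ so that $v'<0$ for $x\geq x_0+1$, keeping $v>1/4$ up to $x_0+3$. For $x\geq x_0+1$, replace the equation for $r$ by
$$r'=\xi(x)(1+r^2)^{-1/2},$$
where $\xi$ decreases smoothly from $1$ to $0$ and vanishes for $x\geq x_0+2$. Both \eqref{eq-cap} and $\lambda_1>0$ persist.

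The disc now ends in a cylinder of radius $R\geq r(x_0)$. Scale that radius to $1$. On the cylinder, $F$ is then strictly convex and increases towards the centre with slope greater than $R/4$. For large $x_0$ this slope exceeds $5K+1$. We can then join $F$ to $Kt^2/2$, up to an additive constant, by a strictly convex function on a further piece of cylinder.
\end{proof}

\begin{prop}\label{prop-handle}
Let $W'$ be obtained from a $k$-admissible manifold $W^m$ by attaching a handle of index $j$. Then $W'$ is $k$-admissible in each of these cases:
\begin{enumerate}
\item $j\geq3$;
\item $k=2$, $m\geq5$ and $j\in\{1,2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\ell=m-j$ and $\Sigma=\partial W$. We first deform the collar so that the attaching region becomes the end of a product tube.

\smallskip
\emph{The collar.} Identify the open attaching region with $S^{j-1}\times\Omega$, where
$$\Omega=\{(t_0,y_0)\in S^\ell\subset\RR\times\RR^\ell:\ t_0>-3/4\}.$$
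This is an open $\ell$-disc, and a point if $\ell=0$. Choose a metric $h$ on $\Sigma$ equal to $g_{S^{j-1}}+g_{S^\ell}$ on $S^{j-1}\times\{t_0\geq-2/3\}$.

Let $\beta:\Omega\to[0,1]$ be smooth, vanish exactly on $\{t_0\geq-1/2\}$, and equal $1$ on $\{t_0\leq-3/5\}$. Let $\eta(s)$ be smooth, positive for $s<2$, and zero for $s\geq2$. For $1\leq s\leq4$, set
$$h_s=r^2g_{S^{j-1}}+s^2g_{S^\ell},\qquad r=s^\beta\exp\Big((1-\beta)\int_2^s\eta\Big)$$
on $S^{j-1}\times\{t_0\geq-2/3\}$. Set $h_s=s^2h$ elsewhere.

Then $\partial_sh_s\geq0$. It is positive definite except in the directions of $S^{j-1}$ over the set
$$\mathcal C=\{s\geq2,\ t_0\geq-1/2\}.$$
The same is true of $\nabla^2(s^2/2)=ds^2+\frac s2\partial_sh_s$. Over $\mathcal C$, the metric $ds^2+h_s$ is the product of the unit $S^{j-1}$ and a Euclidean region, with coordinates $(t,y)=s(t_0,y_0)$.

If $j\geq3$, the Ricci tensor is positive on the kernel of $\nabla^2(s^2/2)$, so (a) applies. If $j\leq2$, that kernel has dimension at most one, so $\nabla^2(s^2/2)$ is $2$-positive. In all cases Lemma \ref{lem-collar} gives a pair with this collar. Over $\mathcal C$ its weight is
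$$f=\tfrac12Kt^2+\tfrac12K|y|^2 .$$
The product metric and this weight extend over $\mathcal C$ to all $s\geq2$, with $\Ric_f$ $k$-positive.

\smallskip
\emph{The tube.} Suppose $\ell\geq1$. Choose a smooth convex solid of revolution $\mathcal K\subset\RR\times\RR^\ell$ that agrees with the ball of radius $4$ for $t\leq-1$, and with a cylinder $\{|y|\leq c\}$ for $t\geq0$. It contains the ball of radius $3$.

Over $\mathcal C$, replace the region $\{s\leq4\}$ by $\mathcal C\cap\mathcal K$. The two boundaries agree where $-2\leq t\leq-1$, so the new boundary is smooth and convex. Now cut off at $t=5$. The resulting manifold is $W$, with a corner along the edge of the attaching region. It ends in the weighted product
$$\big(S^{j-1}\times[4,5],\ Kt^2/2\big)\times(Y,\phi),\qquad Y=\{|y|\leq c\},\quad \phi=K|y|^2/2 .$$
If $\ell=0$, we get this directly, with $Y$ a point. It remains to extend over the handle $D^j\times Y$, keeping $D^j\times\partial Y$ convex.

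\smallskip
\emph{Index $j\geq3$.} Take the product of $(Y,\phi)$ with the cap from Lemma \ref{lem-cap}.

\smallskip
\emph{Index $j=1$.} Join the two ends by a long interval, with a weight $F$ satisfying $F''>-K$. On the product with $Y$, the eigenvalues of $\Ric_f$ are $F''$, once, and $K$. So $\Ric_f$ is $2$-positive.

\smallskip
\emph{Index $j=2$.} Fix a disc $(C,g_C)$ whose boundary collar is a cylinder of radius $1$. Fix a function $F_C$ that, on this collar, is a strictly convex function of the distance from the boundary, with inward slope greater than $5K+1$. Since $\ell\geq3$, Proposition \ref{prop-twist} applies. Scale the resulting metric by $L^2$, where $L=\eps^{-1}$. Near its end, it is the product of $Y$ with a cylinder of radius $L$.

We join this to the tube by the product of $Y$ with an annulus $dt^2+\rho(t)^2d\theta^2$ of weight $F(t)$. Put $J=\rho F'-2\rho'$. On the annulus,
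$$\tr\Ric_F=\frac{J'}\rho,$$
and the eigenvalue in the $\theta$-direction is $(F'\rho'-\rho'')/\rho$.

At the tube we have $\rho=1$ and $J=Kt$, with $t$ near $5$. At the cap we have $\rho=L$, $J>5K+1$ and $J'>0$. Interpolate over a long interval, with $J'>0$ and with $\rho'$ and $\rho''$ small. Define $F$ by $F'=(J+2\rho')/\rho$, and adjust $F_C$ by a constant.

The trace is then positive, and the $\theta$-eigenvalue has absolute value less than $K$. So both eigenvalues exceed $-K$, and the product with $Y$ has $2$-positive $\Ric_f$.
\end{proof}

\subsection{Removing handles}

A submanifold $Z\subset W$ is \emph{neat} if $\partial Z=Z\cap\partial W$ and $Z$ meets $\partial W$ transversely.

\begin{prop}\label{prop-drill}
Let $W^m$ be $1$-admissible, and let $Z\subset W$ be a compact neat submanifold of codimension at least three. Then the complement of an open tubular neighborhood of $Z$ is $1$-admissible.
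\end{prop}

\begin{proof}
Write $z=\dim Z$ and $m=z+p+1$, so that $p\geq2$. By Lemma \ref{lem-collar}, assume that $g=ds^2+s^2h$ near $\partial W$. After an isotopy, $Z$ is a product in this collar.

Write $g=e^{2b}\hat g$, where $\hat g=(d\log s)^2+h$ near $\partial W$. Let $r$ be the $\hat g$-distance from $Z$. Near $\partial Z$ it is independent of $s$. All metrics constructed below have the form
$$e^{2b+2\varphi(r)}\big(\hat g+(\lambda(r)^2-1)dr^2\big).$$
For such a metric, $\partial W$ is strictly convex and is orthogonal to the level sets of $r$.

\smallskip
\emph{Step 1: a conformal change.} We use the time change of a weighted manifold, as in \cite{Stu}. The Bakry--\'Emery tensor of $(e^{2\varphi}g,\ f+(m-2)\varphi)$ is
$$\Ric_f-(\Delta_f\varphi)g-(m-2)d\varphi^2-df\otimes d\varphi-d\varphi\otimes df .$$
If $\varphi=a\log u$ with $0<a\leq1/(2m)$, this is at least
$$\Ric_f-a\Big(\frac{\Delta_fu}u+2|df|^2\Big)g .$$
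Fix $a$ so small that $\Ric_f>2a|df|^2g$.

Since $p\geq2$, we have $\Delta_fr^{-1/2}<0$ near $Z$. Take $u=1+\eps\chi(r)r^{-1/2}$, where $\chi\geq0$ is supported in a thin tube and equals $1$ near $Z$. Then $\Delta_fu/u\leq C\eps$. Fix $\eps$ small. The new Bakry--\'Emery tensor is then positive on $W\setminus Z$.

\smallskip
\emph{Step 2: the model neck.} Rescalings of the new pair at points of $Z$ converge to
$$r^{-a}(dr^2+r^2g_{S^p}+g_{\RR^z}),\qquad -\tfrac12(m-2)a\log r .$$
Put $c=1-a/2$, $\alpha=1/c-1$ and $x=r^c/c$. This model has the form
\begin{equation}\label{eq-model}
dx^2+\rho(x)^2g_{S^p}+(cx)^{-2\alpha}g_{\RR^z},\qquad\text{with weight }\psi(x).
\end{equation}
For any pair of this form, put
$$\theta=x\rho'/\rho,\qquad \mu=-x\psi',\qquad E=\mu+p\theta-1-z\alpha .$$
By \eqref{eq-warp}, the eigenvalues of $x^2\Ric_\psi$ are
\begin{align*}
\lambda_x&=\mu-x\mu'-z\alpha(1+\alpha)+p(\theta-\theta^2-x\theta'),\\
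\lambda_Z&=\alpha E,\\
\lambda_S&=(p-1)x^2/\rho^2-x\theta'-\theta E .
\end{align*}
Initially $\theta=1$, $\mu=(m-2)\alpha$ and $x/\rho=1+\alpha$. This gives
$$\lambda_x=\alpha(p-1-z\alpha),\qquad \lambda_Z=\lambda_S=(p-1)\alpha(1+\alpha).$$
All three are positive, since $z\alpha<1$.

We leave the model unchanged for $r\geq1$ and modify it as $x$ decreases. First let $\theta$ rise from $1$ to a constant $\theta_1>1$, with $\theta_1-1$ and $x\theta'$ small. The ratio $x/\rho$ only grows, so all three eigenvalues stay positive. Moreover, $x/\rho\to\infty$ as $x\to0$.

Next, on $[x_1/4,x_1]$, prescribe $\mu$ and $\theta$ as fixed functions of $x/x_1$. As $x$ falls from $x_1$ to $x_1/2$, let $\mu$ rise monotonically to a constant $\mu_1$. As $x$ falls from $x_1/2$ to $x_1/4$, let $\theta$ fall monotonically to $-\alpha/2$. Choose $\mu_1$ so large that $\lambda_x$ and $\lambda_Z$ remain positive. This choice is independent of $x_1$. Then choose $x_1$ so small that the first term of $\lambda_S$ dominates the others.

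At $x=x_1/4$, both warping functions in \eqref{eq-model} increase as $x$ decreases. So the region $\{x\geq x_1/4\}$ has strictly convex boundary.

\smallskip
\emph{Step 3: inserting the neck.} Since $\theta+\alpha>0$, the function $r=\rho(cx)^\alpha$ is a coordinate on the modified model. It ranges over an interval $[r_*,\infty)$ and agrees with the old $r$ for $r\geq1$. The modified model is therefore
$$e^{2\varphi_1(r)}r^{-a}\big(\lambda(r)^2dr^2+r^2g_{S^p}+g_{\RR^z}\big),
\qquad -\tfrac12(m-2)a\log r+\psi_1(r),$$
where $\varphi_1=\psi_1=0$ and $\lambda=1$ for $r\geq1$.

For small $\tau>0$, define on $\{r\geq\tau r_*\}\subset W$
\begin{align*}
g_\tau&=e^{2\varphi_1(r/\tau)}u^{2a}e^{2b}\big(\hat g+(\lambda(r/\tau)^2-1)dr^2\big),\\
f_\tau&=f+(m-2)a\log u+\psi_1(r/\tau).
\end{align*}
For $r\geq\tau$ this is the pair from Step 1.

On $\{\tau r_*\leq r\leq\tau\}$, use Fermi coordinates about a point of $Z$, dilated by $\tau^{-1}$. Rescale the metric by a constant and shift the weight by a constant. As $\tau\to0$, the pair converges smoothly to the modified model, uniformly in the point of $Z$. Hence, for small $\tau$, the Bakry--\'Emery tensor is positive and the new face is strictly convex. Round the corner using (b).
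\end{proof}

The cocore of a handle of index $j$ is a neat submanifold of codimension $j$, and deleting a tubular neighborhood of it removes the handle. So $1$-admissibility is preserved both by attaching and by removing handles of index at least three.

\section{Proofs of the main results}\label{sec-proof}

We use the following theorem of Wall \cite{Wall}.

\begin{theorem}\label{thm-wall}
Let $V^m$ be a compact connected cobordism from $\partial_-V$ to a possibly empty manifold $\partial_+V$. Suppose that $(V,\partial_-V)$ is $r$-connected and $r\leq m-4$. Then $V$ is obtained from a collar of $\partial_-V$ by attaching handles of index greater than $r$.
\end{theorem}

\subsection{Proof of Theorem \ref{thmC}}

\begin{proof}[Proof of (1)]
Apply Theorem \ref{thm-wall}, with $r=1$, to the complement of an open ball in $W$. We get a handle decomposition of $W$ with one $0$-handle and no $1$-handles. Let $W_2$ be the union of the handles of index at most two, and let $q$ be the number of $2$-handles.

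Since $m-1\geq4$, the attaching circles form a trivial link in $S^{m-1}$. So $W_2$ is a boundary connected sum of $q$ linear $D^{m-2}$-bundles over $S^2$. Each of them splits off a trivial line, because $\pi_1SO(m-3)\to\pi_1SO(m-2)$ is onto. Hence $W_2$ is a linear $D^{m-3}$-bundle over the boundary connected sum of $q$ copies of $S^2\times[0,1]$.

This base is $S^3$ with $q+1$ open balls removed, which is $1$-admissible by Proposition \ref{prop-drill}. Lemma \ref{lem-bundle} shows that $W_2$ is $1$-admissible. Proposition \ref{prop-handle} then shows that $W$ is.
\end{proof}

\begin{proof}[Proof of (2)]
Let $\Gamma=\pi_1(W)\subset SU(d)$. The closed manifold $X=SU(d)/\Gamma$ has positive Ricci curvature and fundamental group $\Gamma$. The group $\pi_2(W)=H_2(\widetilde W)$ is finitely generated, say by $q$ elements.

Choose a handle decomposition of $X$, and add $q$ cancelling pairs of handles of indices two and three. Let $X_2$ be the union of the handles of index at most two. Removing the other handles one at a time, Proposition \ref{prop-drill} shows that $X_2$ is $1$-admissible.

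The manifold $X_2$ is homotopy equivalent to the wedge of $q$ copies of $S^2$ with a $2$-complex whose fundamental group is $\Gamma$. So there is a map $X_2\to W$ that is an isomorphism on $\pi_1$ and onto on $\pi_2$. Since $m\geq2\dim X+1$, we may take it to be an embedding in the interior of $W$. Its normal disc bundle $T\subset W$ is $1$-admissible by Lemma \ref{lem-bundle}, and $(W,T)$ is $2$-connected.

Let $V=W\setminus\operatorname{int}T$. The manifold $T$ has handles of index at most two, so it is built from $\partial T$ by handles of index at least $m-2\geq5$. It follows that $\partial T$ and $V$ are connected, and that the inclusions $\partial T\subset T$ and $V\subset W$ are isomorphisms on $\pi_1$.

By excision and the relative Hurewicz theorem in the universal covers, $(V,\partial T)$ is $2$-connected. By Theorem \ref{thm-wall}, $W$ is obtained from $T$ by attaching handles of index at least three. Proposition \ref{prop-handle} completes the proof.
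\end{proof}

\begin{proof}[Proof of (3)]
Take a handle decomposition of $W$ with one $0$-handle. A Euclidean ball with weight $|x|^2$ is $2$-admissible, and Proposition \ref{prop-handle} applies to every other handle.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Clearly (3) implies (2), and (2) implies (1) by Myers' theorem.

Suppose that $\pi_1(B)$ is finite. Then it embeds in some $SU(d)$. By Theorem \ref{thmC}(2), $B\times D^a$ is $1$-admissible for a sufficiently large $a$. By Lemma \ref{lem-sphere},
$$\partial(B\times D^a\times D^{N+1})=B\times S^{N+a}$$
has positive Ricci curvature for all large $N$. \qed

\subsection{Proof of Theorem \ref{thmB}}

We may assume that $B$ is connected. For (1), the manifold $B\times D^5$ is $2$-admissible by Theorem \ref{thmC}(3). Apply Lemma \ref{lem-sphere} as above.

For (2), take a metric $g$ on the surface $B$, with Gauss curvature $K_g$. Choose a smooth function $K'$ that has the same integral as $K_g$ and is positive outside a closed disc. Solve $\Delta u=K_g-K'$. The metric $e^{2u}g$ has curvature $e^{-2u}K'$. Now apply Proposition \ref{prop-twist} with $F=0$ and $Y=S^N$. Since $\phi=0$, the Ricci tensor of the resulting metric is $2$-positive. \qed

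\section{Further examples and remarks}\label{sec-eg}

\begin{exam}[The question of Wei and Wylie]\label{eg-ww}
A smooth sextic hypersurface in $\mathbf{CP}^5$ is a closed simply connected spin $8$-manifold with $\widehat A$-genus $2$. By Lichnerowicz's theorem it has no PSC metric, and hence none of positive Ricci curvature. By Theorem \ref{thmC}(1), it has a metric and a weight with $\Ric_f>0$. The same holds for exotic spheres with nonzero $\alpha$-invariant.
\end{exam}

\begin{exam}[Homotopy types]
Let $X$ be a finite connected complex with finite fundamental group. Let $W$ be a smooth regular neighborhood of $X$ in a Euclidean space of large dimension. By Theorem \ref{thmC}(2) and Lemma \ref{lem-sphere}, $M=\partial(W\times D^{N+1})$ has positive Ricci curvature for large $N$. The projection $M\to W$ has a section and is $N$-connected. So every such $X$ is a homotopy retract of a closed manifold of positive Ricci curvature.
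\end{exam}

\begin{exam}[Surgery]
Let $M^m$ be closed with $\Ric_f>0$, and perform surgery on an embedded $S^p$, where $2\leq p\leq m-3$. This removes a tubular neighborhood of a submanifold of codimension at least three, and then attaches handles of indices $p+1$ and $m$. By Propositions \ref{prop-drill} and \ref{prop-handle}, the result again has $\Ric_f>0$. No hypothesis on the metric near the sphere is needed; compare \cite{RT}.
\end{exam}

\begin{exam}[Dimension four]
Let $B$ be a closed orientable surface of positive genus. Then $B\times S^2$ has $2$-positive Ricci curvature, and its universal cover has macroscopic dimension $2$. So in dimension four, Gromov's bound $n-2$ for PSC manifolds is not improved by assuming $2$-positive Ricci curvature. Xu \cite{Xu} found related failures for a different family of intermediate curvatures. Those failures occur only in higher dimensions.
\end{exam}

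\begin{remark}
In Theorems \ref{thmA} and \ref{thmB}(1), our threshold for $N$ depends on $B$. We do not know whether it can be bounded in terms of $\dim B$ and $\pi_1(B)$ alone.
\end{remark}

\end{document}
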